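# Universal dynamics of a nearly round body rolling on a plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arbitrarily $C^\infty$-close to the round ball there is a homogeneous, smooth, strictly convex body whose rolling motion on a plane is universal. This means that its Poincaré return maps on one energy level are dense among all orientation-preserving embeddings of the three-dimensional ball into $\mathbb R^3$. The body has infinitely many hyperbolic strange attractors, and such attractors occur for open sets of bodies. The result holds with or without gravity.

## 1. Introduction

Anahory Simoes, Marrero and Martín de Diego [1] introduced nonholonomic Jacobi fields to describe how neighbouring nonholonomic trajectories separate. In Riemannian geometry the Jacobi equation is symplectic, which severely restricts the dynamics. We ask which restrictions survive in nonholonomic mechanics. We show that no robust restriction on return maps survives, even for the classical problem of a convex body rolling without slipping on a plane.

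Take a body of mass one, and a body frame at its centre of mass. Let $\mathbb I$ be the inertia tensor, $\omega$ the angular velocity, $\gamma\in S^2$ the downward vertical, and $g\ge0$ the gravity. Let $h$ be the support function, extended to be homogeneous of degree one. The contact point is $r=\nabla h(\gamma)$. With $A=\mathbb I+|r|^2\mathrm{Id}-r\otimes r$, the Lagrange–d'Alembert equations, reduced by the motions of the plane, are (see [6])
$$\dot\gamma=\gamma\times\omega,\qquad A\dot\omega=A\omega\times\omega+(r\cdot\omega)\dot r-(r\cdot\dot r)\omega+g\,\gamma\times r.\tag{1}$$
They preserve the energy $\frac12\omega\cdot A\omega+gh(\gamma)$, whose regular levels have dimension four. For $g=0$ this is a kinetic system in the sense of [1].

Let $\mathbb B\subset\mathbb R^3$ be the closed unit ball. Let $\mathrm{Emb}$ be the space of orientation-preserving smooth embeddings $\mathbb B\to\mathbb R^3$, with the $C^\infty$ topology. Suppose that $\psi$ embeds a larger ball $R\mathbb B$ in an energy level, transversally to the flow. Suppose also that the first return map $\Pi$ to this transversal is smooth on $\psi(\mathbb B)$ and takes it into the interior. We call $\psi^{-1}\Pi\psi|_{\mathbb B}$ a *return map*.

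**Theorem 1.** *Fix $g\ge0$, $E>g$, an integer $K\ge2$ and $\varepsilon_0>0$. There is a strictly convex body of constant density, with $C^\infty$ support function satisfying $\|h-1\|_{C^K(S^2)}<\varepsilon_0$, whose return maps on the energy level $E$ are dense in $\mathrm{Emb}$.*

**Corollary 2.** *The body can be chosen with the following properties.*

1. *Every locally maximal hyperbolic set of a map in $\mathrm{Emb}$, lying in the interior of $\mathbb B$, occurs up to conjugacy infinitely many times in its return maps. In particular, its flow has infinitely many hyperbolic strange attractors, each with an open basin and an SRB measure with a positive Lyapunov exponent.*
2. *For each $n$, all sufficiently close bodies have at least $n$ such attractors, at all sufficiently close energies. These bodies include homogeneous ones with polynomial support function. The same holds for any other robust class of attractors in $\mathrm{Emb}$, such as the discrete Lorenz attractors of [17].*
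3. *The linearized Poincaré maps of its periodic orbits, that is, the reduced monodromies of the nonholonomic Jacobi equation, are dense in $GL^+(3,\mathbb R)$ up to conjugacy.*

**Previous results.** Integrable cases and invariant measures of (1) are surveyed in [6]. Dullin and Tsygvintsev [10] proved analytic non-integrability for a class of ellipsoids. Borisov and Mamaev [7] discovered strange attractors numerically in the rattleback, or Celtic stone. A. and S. Gonchenko [12] found discrete Lorenz attractors there, also numerically; see [8] for a review. I know of no earlier proof that (1) has a strange attractor for any body.

Turaev [16] proved that universal diffeomorphisms exist arbitrarily near the identity; see [14] for recent developments. His perturbations are arbitrary in phase space. Within restricted physical classes, Berger, Florio and Peralta-Salas [5] obtained two-dimensional area-preserving universality for steady Euler flows. Garrido and Martín [11] obtained a weak form of universality in celestial mechanics.

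Theorem 1 gives full, nonconservative universality in dimension three, although the only freedom is the shape, a single function of two variables. It does not assert that universal bodies are generic or analytic, and it does not address the particular parameters used in the numerical studies.

**Method.** Sections 2–4 construct a nearly round body with a periodic orbit whose Poincaré map is the identity to infinite order, and all of whose finite jets can be moved freely by changing the shape. Section 5 produces an arbitrary return map near this orbit.

Starting from a flat orbit is Turaev's idea [16], but his construction from that orbit has to be replaced. We also use jet perturbations in the spirit of Klingenberg and Takens [13], arguments of Goh and Krener from control theory [2], and the shears of Andersén and Lempert [3].

## 2. Perturbations of the round ball

Until Section 6, the shape and the inertia tensor are independent. We take
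$$h=1+f,\qquad \mathbb I_\mu=\kappa\,\mathrm{Id}+\mu(e_1\otimes e_3+e_3\otimes e_1),\qquad\kappa=2/5,$$
with $f$ and $\mu$ small.

On $S^2$ use longitude $\phi$ and colatitude $\pi/4+x$, with unit coordinate vectors $e_\phi,e_x$. An *arc* is an open interval $J\subset(0,2\pi)$. A function is *over $J$* if it is smooth and compactly supported in $\{\phi\in J,\ |x|<\pi/8\}$. Until Section 6, all perturbations are of this kind. The notation $ax^m$ means $a(\phi)x^m$ times a fixed cutoff in $x$, equal to one near $0$.

### Volume

Put $W=\nabla^2h$ and $\hat\gamma v=\gamma\times v$, so that $\dot r=W\hat\gamma\omega$ and $W\gamma=0$. Put $\mathsf d=\kappa+|r|^2$. The divergence of (1) with respect to $d\gamma\,d\omega$ is
$$r\cdot A^{-1}\dot r+(r\cdot\omega)\operatorname{tr}(A^{-1}W\hat\gamma)-(r\cdot\dot r)\operatorname{tr}A^{-1}-Wr\cdot(\gamma\times A^{-1}\omega).$$
The logarithmic time derivative of $\sqrt{\det A}$ cancels the first and third terms. So the divergence with respect to $\sqrt{\mathsf d\det A}\,d\gamma\,d\omega$ is
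$$\Delta=(r\cdot\omega)\operatorname{tr}(A^{-1}W\hat\gamma)-Wr\cdot(\gamma\times A^{-1}\omega)+r\cdot\dot r/\mathsf d.\tag{2}$$
This vanishes when $f=0$. It also vanishes when $\mu=0$, as one sees by substituting $A^{-1}=(\mathrm{Id}+r\otimes r/\kappa)/\mathsf d$. These are the invariant measures of Chaplygin and Yaroshchuk; see [6].

### The Poincaré map

For $f=\mu=0$, the vector $\omega=-\Omega\mathbf n$ is constant, where $\Omega=|\omega|$. The vector $\gamma$ rotates about $\mathbf n$ at a constant angle $\theta$. On the level $E$, the spin
$$s=\gamma\cdot\omega=-\sqrt{2(E-g)}\,\cos\theta\big/\sqrt{\kappa+\sin^2\theta}$$
has positive derivative in $\theta$. Our reference orbit is $\mathbf n=e_3$, $\theta=\pi/4$, and our section is $\Sigma=\{\phi=0\}$ in the level $E$.

The invariant volume induces a rotation-invariant volume on the space of orbits. We can therefore choose coordinates $u$ in which this volume is constant, as follows. The pair $(u_1,u_2)$ is the azimuthal equal-area projection of $\mathbf n$ centred at $e_3$. The coordinate $u_3=\theta-\pi/4+\cdots$ is a function of $\theta$. On the orbit $u$,
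$$x=\xi_\phi\cdot u+O(|u|^2),\qquad \xi_\phi=(\cos\phi,\sin\phi,1).$$
For $\mu\ne0$, adjust $u_3$ smoothly in $\mu$ so that the flux volume on $\Sigma$ remains constant. The Poincaré map $P_{f,\mu}$ then satisfies
$$\log\det DP_{f,\mu}=\int\Delta\,dt=\mu\Lambda_{f,\mu},\tag{3}$$
with $\Lambda$ smooth in all its arguments.

We record the first-order volume change in an extra variable:
$$T_f(u,z)=\big(P_{f,0}(u),\ z+\Lambda_{f,0}(u)\big).$$
We have $T_0=\mathrm{id}$. If the arc of $f$ precedes that of $\tilde f$, then $T_{f+\tilde f}=T_{\tilde f}\circ T_f$. Rotation by $\pi$ about $e_3$ reverses the sign of $\mu$. Hence shifting the longitude of $f$ by $\pi$ conjugates $T_f$ by
$$\rho(u_1,u_2,u_3,z)=(-u_1,-u_2,u_3,-z).$$

Write
$$T_{\sigma f}=\mathrm{id}+\sigma Lf+\sigma^2Q(f)+\sigma^3C(f)+\cdots,$$
and let $Q(f,\tilde f)$ be the polarization of $Q$. We regard these coefficients as vector fields independent of $z$, and write $X^3$ for the $u_3$-component of a field $X$. Give $u^\alpha\partial_{u_i}$ the *weight* $|\alpha|-1$, and $u^\alpha\partial_z$ the weight $|\alpha|$. Put $\xi^\perp=(-\xi_2,\xi_1,0)$.

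**Lemma 3.**

*(a) If $f=ax^m$ and $\tilde f=\tilde ax^n$, then $Lf$ has weight at least $m-2$, and $Q(f,\tilde f)$ has weight at least $m+n-4$.*

*(b) For $m\ge1$, the part of $L(ax^m)$ of weight $m-2$ is $\int a(\phi)Z_m(\phi)\,d\phi$, where*
$$Z_m(\phi)=c_1m(\xi_\phi\cdot u)^{m-1}\xi_\phi^\perp+c_2m(m-1)\sin\phi\,(\xi_\phi\cdot u)^{m-2}\partial_z,\qquad c_1c_2\neq0.$$

*(c) We have $(Lf)^3=0$ and $Q(f)^3=Y(df\otimes df)$. Here, for a symmetric tensor $S$ on the sphere,*
$$Y(S)(u)=\frac{du_3/ds}{1+\kappa}\int S(\omega^\top,\dot\gamma)\,dt,$$
*the integral is along the orbit $u$ of the ball, and $\omega^\top$ is the tangential part of $\omega$.*

*Proof.* For $\mu=0$, taking the scalar product of (1) with $r$ gives $r\cdot\dot\omega=0$. Hence
$$\mathsf d\,\dot\omega=(r\cdot\omega)(\dot r+\omega\times r)-(r\cdot\dot r)\omega+g\,\gamma\times r.\tag{4}$$
Write $r=h\gamma+p$, where $p$ is the spherical gradient of $h$. The scalar product of (4) with $\gamma$ gives
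$$\mathsf d\,\dot s=(p\cdot\omega)\dot h-s\,p\cdot\dot p.$$
For $h=1+\sigma f$ the right side is $O(\sigma^2)$, and at that order its last term is a total derivative. This proves (c).

For (a), use $\phi$ as time. As coordinates use the first integrals of the ball, namely $u$ and its energy minus $E$. The functions $x$ and $dx/d\phi$ vanish at the origin of these coordinates.

The velocities of these coordinates are smooth functions of the perturbations $\delta r$ and $d(\delta r)/d\phi$, and vanish with them. For $f=ax^m$, both perturbations vanish to order at least $m-1$. The velocity of $z$ depends in the same way on $\delta r$ and $\delta W$, which vanish to order at least $m-2$. So the linear and bilinear terms of the vector field have the stated weights. Since the weight of $DX\cdot\tilde X$ is at least the sum of the weights of $X$ and $\tilde X$, Picard iteration proves (a).

For (b), linearize (4) and discard total derivatives. The total change of $\omega$ is
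$$\frac1{1+\kappa}\int(s\omega+g\gamma)\times\nabla f\,dt.$$
The term of lowest weight comes from $f_xe_x$. On the reference orbit, $(s\omega+g\gamma)\times e_x=(s^2+g)e_\phi$. This gives $c_1=-(s^2+g)/((1+\kappa)\Omega^2)$.

In (2), the term of lowest weight comes from $\delta W=f_{xx}\,e_x\otimes e_x+\cdots$, and equals $-sf_{xx}\,e_\phi\cdot A^{-1}e_x$. Differentiating in $\mu$ gives $c_2=s/(\sqrt2(1+\kappa)^2\Omega)$. Both constants are nonzero because $s\ne0$. ∎

If the only nonzero entries of $S$ in the frame $(e_x,e_\phi)$ are $S_{x\phi}=S_{\phi x}=ax^n$, then
$$Y(S)=c_3\int a(\phi)(\xi_\phi\cdot u)^n\,d\phi+O(|u|^{n+1}),\qquad c_3\neq0.\tag{5}$$

**Lemma 4.** *Let $\nu$ be a linear functional of a finite jet at $u=0$, with $\nu\circ Y\ne0$. Let $\beta$ be the symmetric bilinear form with $\beta(f,f)=\nu Y(df\otimes df)$. Let $\mathcal K$ be a subspace of finite codimension in the functions over an arc. There is an integer $N\ge1$ such that $\beta(ax^m,ax^m)=0$ whenever $2m>N$, and one of the following holds.*

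*(i) There are $ax^m,\tilde ax^n\in\mathcal K$ with $m>n\ge0$, $m+n=N$ and $\beta(ax^m,\tilde ax^n)\ne0$.*

*(ii) $N=2$, and $\beta$ is indefinite on $\mathcal K$.*

*In either case $\beta$ is indefinite on $\mathcal K$.*

*Proof.* Since $\omega^\top\perp\dot\gamma$, the operator $Y$ annihilates multiples of the metric. Thus
$$\nu Y(S)=\int\Big(\sum_{k\le k_1}\alpha_k(\phi)\,\partial_x^kS_{x\phi}+\sum_{k\le k_2}\beta_k(\phi)\,\partial_x^k(S_{xx}-S_{\phi\phi})\Big)\Big|_{x=0}d\phi.$$
The coefficients are analytic, and $\alpha_{k_1},\beta_{k_2}\not\equiv0$; we put $k_i=-\infty$ for an empty sum. Let $N=\max(k_1+1,k_2+2)$. The vanishing assertion follows by counting powers of $x$. There are three cases.

- If $N=k_1+1$, take $(m,n)=(N,0)$. The form is a nonzero multiple of $\int\alpha_{k_1}a\tilde a'$.
- If $N>k_1+1$ and $N\ge3$, take $(m,n)=(N-1,1)$. The form is a nonzero multiple of $\int\beta_{k_2}a\tilde a$.
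- Otherwise $k_2=0$ and $k_1\le0$. Then $\beta(ax,ax)=\int\beta_0a^2$ and $\beta(a,a)=-2\int\beta_0(a')^2$.

In the first two cases the form is local and nonzero on every subarc. It therefore has infinite rank and cannot vanish on subspaces of finite codimension, which gives (i). In the third case, restrict to a subarc where $\beta_0\ne0$ to get (ii). ∎

## 3. An orbit that is flat to finite order

Fix $K$, and put $J_0=(1/2,1)$. All jets are taken at $u=0$.

**Proposition 5.** *Let $\mathcal N$ be a $C^\infty$ neighbourhood of $0$. For all sufficiently small $\mu$ and all sufficiently $C^\infty$-small $f_*$ over $J_0$, there is $f\in\mathcal N$ over $(1,2\pi)$ with $j^KP_{f_*+f,\mu}=\mathrm{id}$.*

By Lemma 3(c), the linearized problem is not surjective. We use the quadratic and cubic terms instead.

Let $\mathfrak g$ be the space of $K$-jets of fields $X(u)\cdot\partial_u+\Lambda(u)\partial_z$ with $\operatorname{div}X=0$. Let $\mathfrak h\subset\mathfrak g$ be defined by $X^3=0$. Let $\mathfrak g_2\supset\mathfrak h$ consist of the jets for which $X^3$ is the $K$-jet of some $Y(S)$.

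Call $f$ *neutral* if $j^{K+1}Lf=0$. For neutral $f$, volume preservation and Lemma 3(c) show that the $K$-jets of $Q(f)$ and $C(f)$ lie in $\mathfrak g_2$ and $\mathfrak g$, respectively. We use the same symbols for these jets.

If $f_i$ are neutral functions over disjoint arcs, then $j^{K+1}(T_{\sigma_if_i}-\mathrm{id})=O(\sigma_i^2)$. Composing these maps gives
$$j^K(T_{\sum\sigma_if_i}-\mathrm{id})=\sum\big(\sigma_i^2Q(f_i)+\sigma_i^3C(f_i)\big)+O(|\sigma|^4).\tag{6}$$
We call a sum of neutral functions over disjoint arcs a *packet*.

We will also use the following *cancellation property*. After integration by parts, $j^{K+1}L(ax^m)=\int a(\phi)v_m(\phi)\,d\phi$ with $v_m$ analytic. The range of this map is therefore the same over every arc. So any $ax^m$ can be made neutral by adding some $\tilde ax^m$ over any other prescribed arc.

**Lemma 6.** *Let $\lambda\in\mathfrak g^*$ satisfy $\lambda Q(f)\ge0$ for all neutral $f$ over an arc $J$. Suppose that either $\lambda$ is $\rho$-invariant, or $\lambda Q(f)=0$ for all such $f$. Then $\lambda$ vanishes on $\mathfrak g_2$.*

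*Proof.* It suffices to show that $\lambda|_{\mathfrak h}=0$. For then $\lambda(X)=\nu(X^3)$ for some $\nu$, and Lemma 4 forces $\nu\circ Y=0$.

Suppose instead that $w\ge-1$ is the largest weight on which $\lambda|_{\mathfrak h}$ is nonzero.

*Step 1: $\lambda Q(f)=0$ for every neutral $f=ax^m$ over $J$ with $2m>w+4$.*

On fields of weight greater than $w$, we have $\lambda(X)=\nu(X^3)$ for some $\nu$. By Lemma 3(a), this applies to $Q(f)$. The claim follows if $\nu\circ Y=0$, or if the integer $N$ of Lemma 4 is at most $w+4$.

If $N>w+4$, then alternative (i) of Lemma 4 holds. Together with Lemma 3(a), it gives neutral functions $f_1,f_2$ with $\lambda Q(f_1)=0$ and $\lambda Q(f_1,f_2)\ne0$. This is impossible for a semidefinite form.

*Step 2: $\lambda$ annihilates brackets.*

Let $m>n\ge1$ with $m+n=w+4$. Take four consecutive disjoint subarcs of $J$. Choose $f_1=a_1x^m$ and $f_2=a_2x^n$ arbitrarily over the first two. Choose $f_3=a_3x^m$ and $f_4=a_4x^n$ over the last two, so that $f_1+f_3$ and $f_2+f_4$ are neutral.

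The coefficient of $\sigma\tau$ in $T_{\tau f_4}T_{\sigma f_3}T_{\tau f_2}T_{\sigma f_1}$ gives, as $K$-jets,
$$2Q(f_1+f_3,f_2+f_4)=[Lf_1,Lf_2].$$
By Step 1 and semidefiniteness, $\lambda$ annihilates this bracket. The bracket lies in $\mathfrak h$ and has weight at least $w$. Lemma 3(b) and analyticity now give
$$\lambda[Z_m(\phi),Z_n(\psi)]=0\quad\text{for all }\phi,\psi,\qquad m,n\ge1,\quad m+n=w+4,\quad m\ne n.\tag{7}$$
If $\lambda Q$ vanishes on all neutral functions over $J$, the same argument gives (7) for $m=n$ as well.

*Step 3: a polynomial identity.*

Let $\lambda_w$ be $\lambda$ composed with the projection onto weight $w$. Define homogeneous polynomials of degrees $w+2$ and $w$ by
$$p(\zeta)=c_1\lambda_w(e^{\zeta\cdot u}\zeta^\perp),\qquad p_0(\zeta)=c_2\lambda_w(e^{\zeta\cdot u}\partial_z).$$
They are not both zero. Indeed, divergence-free fields with $X^3=0$ are Hamiltonian in $(u_1,u_2)$, and powers of linear forms span all polynomials.

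Put $\zeta=\sigma\xi_\phi+\tau\xi_\psi$. Since
$$\sum_m\frac{\sigma^m}{m!}Z_m(\phi)=e^{\sigma\xi_\phi\cdot u}\big(c_1\sigma\xi_\phi^\perp+c_2\sigma^2\sin\phi\,\partial_z\big),$$
we obtain
$$\sum_{m,n}\frac{\sigma^m\tau^n}{m!\,n!}\lambda_w[Z_m(\phi),Z_n(\psi)]=c_1\sigma\tau\sin(\psi-\phi)\,G,$$
where $G=p(\zeta)+(\sigma^2\sin\phi+\tau^2\sin\psi)p_0(\zeta)$.

Let $q(\zeta)=\zeta_3^2-\zeta_1^2-\zeta_2^2=2\sigma\tau(1-\cos(\phi-\psi))$. Then $G=R_1(\zeta)-\chi R_2(\zeta)$, where
$$R_1=p+\zeta_2\zeta_3p_0,\qquad R_2=qp_0,\qquad\chi=\frac{\sin\phi+\sin\psi}{2-2\cos(\phi-\psi)}.$$
Write $R_i=q^d\tilde R_i$ with the common exponent $d$ maximal. The coefficient of $\sigma^{w+2-d}\tau^d$ in $G$ is
$$(2-2\cos(\phi-\psi))^d\big(\tilde R_1(\xi_\phi)-\chi\tilde R_2(\xi_\phi)\big).$$
This is not identically zero. The $\tilde R_i$ do not both vanish on the cone $q=0$, and $\chi$ is unbounded as $\psi\to\phi$ whenever $\sin\phi\ne0$.

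If (7) holds also for $m=n$, this is already a contradiction. Otherwise $\lambda$ is $\rho$-invariant, and (7) forces $w+2=2d$. The $\tilde R_i$ are then constants. Invariance makes $p_0=\tilde R_2q^{d-1}$ odd in $(\zeta_1,\zeta_2)$, so $p_0=0$. Then $p=\tilde R_1q^d$, and $p(0,0,1)=0$ gives $p=0$. This is again a contradiction. ∎

**Lemma 7.** *Let $J\subset(1,2)$ be an arc, and consider packets over $J\cup(J+\pi)$.*

*(a) Every element of $\mathfrak g_2$ is $Q(F)$ for some packet $F$.*

*(b) The vectors $C(F)$, for packets with $Q(F)=0$, span $\mathfrak g/\mathfrak g_2$.*

*Proof.* (a) Suppose that $\lambda Q(f)\ge0$ for all neutral $f$ over $J$ or over $J+\pi$. By Lemma 6, the functional $\lambda+\lambda\circ\rho$ vanishes on $\mathfrak g_2$. Both summands are nonnegative on each $Q(f)$, so $\lambda Q(f)=0$. A second application of Lemma 6 gives $\lambda|_{\mathfrak g_2}=0$. Hence these vectors $Q(f)$ generate $\mathfrak g_2$ as a convex cone.

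Apply this to $d=\dim\mathfrak g_2$ disjoint subarcs of $J$. Bárány's colourful Carathéodory theorem [4] states that if a vector lies in the convex cone generated by each of $d$ subsets of $\mathbb R^d$, then it is a nonnegative combination of one element from each. This gives $v=\sum t_iQ(f_i)$ with disjoint arcs, for any $v\in\mathfrak g_2$. By (6), $v=Q(\sum\sqrt{t_i}f_i)$.

(b) Let $\lambda$ annihilate $\mathfrak g_2$ and all these vectors $C(F)$. Write $\lambda(X)=\nu(X^3)$.

Let $f$ be neutral over the first half of $J$. By (a), there is a packet $F$ over the second half and its translate with $Q(F)=-Q(f)$. Applying $\lambda C$ to $F+f$ and $F-f$ gives $\lambda C(f)=0$.

Now take $f_1,f_2,f_3$ over consecutive subarcs of the first half, with $f_1=a_1x^m$ arbitrary, and with $f_2$ and $f_1+f_3$ neutral. Every field $Lf_i$ has zero third component. So the coefficient of $\sigma\tau^2$ in the third component of $T_{\sigma f_3}T_{\tau f_2}T_{\sigma f_1}$ is the derivative of $Q(f_2)^3$ along $Lf_1$. Therefore
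$$\nu\big(Lf_1\cdot\nabla Y(df_2\otimes df_2)\big)=0$$
for all neutral $f_2$ over the middle subarc. Lemma 4, applied to the functional $y\mapsto\nu(Lf_1\cdot\nabla y)$, gives $\nu(Lf_1\cdot\nabla Y(S))=0$ for every $S$.

Suppose that $\nu\ne0$, and let $d$ be the largest degree on which it is nonzero. Use (5) with $m,n\ge1$ and $m+n-2=d$. We get
$$\sin(\psi-\phi)\,\nu\big((\xi_\phi\cdot u)^{m-1}(\xi_\psi\cdot u)^{n-1}\big)=0.$$
Thus $\nu((\zeta\cdot u)^d)=0$ for all $\zeta=\sigma\xi_\phi+\tau\xi_\psi$. These vectors fill a set with nonempty interior, so $\nu$ vanishes in degree $d$. This contradiction proves $\lambda=0$. ∎

*Proof of Proposition 5.* Apply Lemma 7 on disjoint arcs. Choose packets $F_i$ with $Q(F_i)=0$, such that the $C(F_i)$ form a basis of a complement of $\mathfrak g_2$. Choose packets $F_j^\pm$ with $Q(F_j^\pm)=\pm v_j$, where $(v_j)$ is a basis of $\mathfrak g_2$. For $v=\sum s_iC(F_i)+\sum t_jv_j$, put
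$$f(v)=\sum s_i^{1/3}F_i+\sum|t_j|^{1/2}F_j^{\operatorname{sign}t_j}.$$
This depends continuously on $v\in\mathfrak g$. By (6),
$$j^K(T_{f(v)}-\mathrm{id})=v+O(|v|^{4/3}).$$

Let $\mathrm{pr}$ be a linear projection from $K$-jets of vector fields onto divergence-free ones. Define
$$\mathcal F(f,\mu)=\big(\mathrm{pr}\,j^K(P_{f,\mu}-\mathrm{id}),\ j^K\Lambda_{f,\mu}\big)\in\mathfrak g.$$
Fix a small ball in $\mathfrak g$ on which $f(v)\in\mathcal N$ and $|\mathcal F(f(v),0)-v|\le|v|/2$. For small $f_*$ and $\mu$, Brouwer's theorem gives a point $v$ in this ball with $\mathcal F(f_*+f(v),\mu)=0$.

By (3), the corresponding map $P$ satisfies $j^{K-1}\det DP=1$. Since divergence is surjective on jets, the $K$-jets with this property form a manifold near the identity. Its tangent space consists of the divergence-free jets, so $\mathrm{pr}$ is a local chart on it. Hence $j^KP=\mathrm{id}$. ∎

## 4. Controlling every jet

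Fix a body near the ball. Let $P$ be its Poincaré map, and let $x_\phi(u)$ be the value of $x$ at longitude $\phi$ on the trajectory from $u$. From now on we replace $x$ by $x-x_\phi(0)$, so that the trajectory from $0$ lies over $x=0$.

**Lemma 8.** *Adding a small function $\tilde f$ to $h$ changes $P$ into $P\circ(\mathrm{id}+\mathcal L\tilde f+\mathcal R)$, where*
$$\mathcal L\tilde f(u)=\int\Big(\tilde f_x(\phi,x_\phi(u))\,B_\phi(u)+\tilde f(\phi,x_\phi(u))\,B^0_\phi(u)\Big)d\phi,\qquad\|\mathcal R\|_{C^k}=O(\|\tilde f\|^2_{C^{k+4}}).$$
*The vectors $B,B^0$ are smooth and depend smoothly on the body. The estimate is uniform on $C^\infty$-bounded families.*

*Proof.* With $\phi$ as time, the equation for $x$ does not involve the shape. The equation for $\omega$ has the form
$$\frac{d\omega}{d\phi}=\mathcal A(\phi,x,\omega,r)+\mathcal B(\omega,r)\frac{dr}{d\phi}.$$
Variation of constants in the linearized equation expresses the first variation as an integral that is linear in $\delta r$ and $d(\delta r)/d\phi$. Integrating by parts leaves only $\delta r$, which is linear in $\tilde f,\tilde f_x,\tilde f_\phi$.

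Along a trajectory, $\tilde f_\phi=d\tilde f/d\phi-\tilde f_x\,dx/d\phi$. A second integration by parts gives the formula. The vector field depends smoothly on two derivatives of $h$, so Taylor's formula for its flow gives the remainder. ∎

Put $b_\phi=B_\phi(0)$ and $\ell_\phi=dx_\phi(0)$. For the ball, $b_\phi=c_1\xi_\phi^\perp$ and $\ell_\phi(u)=\xi_\phi\cdot u$. In general,
$$\mathcal L\Big(\frac{ax^{k+1}}{k+1}\Big)=\int a(\phi)\,\ell_\phi(u)^kb_\phi\,d\phi+O(|u|^{k+1}).\tag{8}$$
Call the body *rich* if, for every $k\ge0$, the fields $\ell_\phi^kb_\phi$ with $\phi\in J_0$ span all homogeneous vector fields of degree $k$. Richness does not depend on the shape at longitudes after $J_0$.

**Lemma 9.** *There are arbitrarily small $\mu$ and arbitrarily $C^\infty$-small $f_*$ over $J_0$ such that $(1+f_*,\mathbb I_\mu)$ is rich.*

*Proof.* *Step 1: nondegeneracy.* First take $\mu=0$. By (5) and Lemmas 3(c) and 4, there is an arbitrarily small $f_1$ over the middle third of $J_0$ with $\partial_{u_1}P^3(0)\ne0$.

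By closeness to the ball, $b,b'$ are independent, and so are $\ell,\ell',\ell''$; primes denote derivatives in $\phi$. On the first third of $J_0$, the vectors $b_\phi$ span the plane $\{u_3=0\}$. On the last third they span its preimage under $DP(0)$, which is a different plane. Hence $\det(b,b',b'')\ne0$ somewhere: otherwise $b$ would solve a scalar linear equation of order two and stay in one plane.

These conditions persist on some arc $I\subset J_0$ for small $\mu\neq0$.

A perturbation $ax^2/2$ leaves the trajectory from $0$ unchanged, together with $r$ along it. It changes $W$ there by $a\nabla x\otimes\nabla x$. Compare the trace of (8) for $k=1$ with the variation of (3). Since $\Delta$ is divisible by $\mu$, the calculation in Lemma 3(b) gives
$$\ell_\phi(b_\phi)=\mu\,(c_2\sin\phi+o(1))\qquad\text{as }(f_1,\mu)\to0.$$
After shrinking $I$, we may therefore assume that $\ell_\phi(b_\psi)\ne0$ for all $\phi,\psi\in I$.

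*Step 2: on every subarc of $I$, the matrices $N_\phi=b_\phi\otimes\ell_\phi$ generate the Lie algebra $\mathfrak{gl}_3$.* Rescale $N_\phi$ to an idempotent $N$. Then
$$[N,N_\psi]+[N,[N,N_\psi]]=2NN_\psi-2NN_\psi N.$$
The last term is a multiple of $N$. So the Lie algebra contains $b_\phi\otimes\ell_\psi$ for all $\phi,\psi$ in the subarc. By Step 1 these span $\mathfrak{gl}_3$.

*Step 3: linear perturbations.* Adding $ax^2/2$ changes $DP(0)$ to $DP(0)G(a)$ for some matrix $G(a)$. It changes the pairs $(b,\ell)$ after its support to $(G(a)^{-1}b,\ell G(a))$, and leaves the earlier pairs unchanged. We have
$$G(a+\tilde a)=G(\tilde a)G(a)\quad\text{if $a$ precedes $\tilde a$},\qquad \frac{d}{d\sigma}\Big|_{0}G(\sigma a)=\int aN_\phi\,d\phi.$$

The matrices $G(a)$, with $a$ arbitrarily small and supported in a given subarc of $I$, form a set with nonempty interior. This follows by Krener's argument. Suppose that functions supported in an initial part of the subarc produce a submanifold of $GL_3$ of dimension less than nine. By Step 2, the right-invariant fields $N_\phi G$ for $\phi$ in the next part cannot all be tangent to it. Adding one parameter supported there increases the dimension. Start from a point and repeat.

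*Step 4: spanning.* Suppose that $\ell(b)\ne0$ and that $G$ ranges over an open set. The pairs $(G^{-1}b,\ell G)$, with both entries rescaled freely, then fill an open set of pairs. So the fields $(\ell G)^kG^{-1}b$ span all homogeneous fields of degree $k$.

Choose infinitely many consecutive disjoint subarcs of $I$, with a marked longitude between each and the next. Given a proper subspace of the fields of degree $k$, Step 3 provides an arbitrarily small perturbation on the next subarc that puts $\ell^kb$ outside this subspace at the next marked longitude. In this way we build a basis in degree $0$, then in degree $1$, and so on. Later choices do not affect earlier ones. Taking the perturbations to decrease fast enough gives a smooth, arbitrarily small $f_*$. ∎

**Proposition 10.** *There are smooth bodies $(h_0,\mathbb I_\mu)$, with $\|h_0-1\|_{C^K}$ and $|\mu|$ arbitrarily small, such that:*

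1. *$P-\mathrm{id}$ vanishes to infinite order at $0$;*
2. *for every $n$, the $n$-jet of $P$ is a submersive function of the shape at $h_0$, on some finite-dimensional space of perturbations over $J_0$;*
3. *$\ell_\phi(e_3)>0$ and $b_\phi\ne0$ for all $\phi\in[0,2\pi]$.*

*Proof.* Lemma 9 and Proposition 5 give a rich body, $C^\infty$-close to the ball, with $j^KP=\mathrm{id}$. Property 3 holds by closeness.

Let $k>K$. A perturbation $ax^{k+1}/(k+1)$ changes the vector field by terms vanishing to order $k$ along the periodic orbit. It therefore preserves the linearized flow, and the pairs $(b_\phi,\ell_\phi)$. Its nonlinear effect on $P$ is $O(|u|^{2k-1})$. So it changes $j^kP$ by exactly the integral in (8), whatever the size of $a$.

By richness, we can successively remove the terms of $P-\mathrm{id}$ of degrees $K+1,K+2,\dots$. Cut off the $k$-th perturbation at $|x|\le\delta_k$. Its $C^k$ norm is then $O(\delta_k)$. For rapidly decreasing $\delta_k$, the sum is smooth and $C^K$-small. This proves property 1.

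The body is still rich, and the system (8) is triangular in the degree. This proves property 2. ∎

## 5. Realizing an arbitrary return map

A *shear* of $\mathbb R^3$ is a map $U_i\mapsto U_i+p(U_j)$, with $i\ne j$ and $p$ a polynomial, that fixes the other coordinates. An *overshear* will mean a map
$$O_\tau(U)=(U_1,\ e^{\tau U_1}U_2,\ U_3).$$
The next lemma is a real form of the Andersén–Lempert argument [3]; compare [16].

**Lemma 11.** *Finite compositions of shears and overshears are dense in $\mathrm{Emb}$.*

*Proof.* Every $F\in\mathrm{Emb}$ is isotopic to the inclusion: rescale it to its derivative at $0$, and use that $GL^+_3$ is connected. Thus $F$ is the time-one map of a time-dependent vector field. It is therefore a limit of compositions of flows of polynomial fields.

By the product formulas for sums and brackets, the polynomial fields whose flows can be approximated on compact sets by our compositions form a Lie algebra $\mathfrak a$. This algebra is $SL_3$-invariant, because linear shears generate $SL_3$. So it contains $\ell^nb$ whenever $\ell(b)=0$.

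These fields span the fields that are Hamiltonian in a coordinate plane, with the remaining coordinate as a parameter. Hence they span all divergence-free polynomial fields $X$. Finally, $\operatorname{div}[X,U_1U_2\partial_2]=X^1$, which is an arbitrary polynomial. So $\mathfrak a$ contains every polynomial field. ∎

**Proposition 12.** *Let $(h_0,\mathbb I_\mu)$ be as in Proposition 10. Given $F\in\mathrm{Emb}$, $k\ge2$ and $\varepsilon_1>0$, there are a layer $\{c<x<c'\}$, with $0<c<c'<\varepsilon_1$, and a function $\tilde f$ over $J_0$ supported in it, such that:*

- *$\|\tilde f\|_{C^k}<\varepsilon_1$;*
- *the body $(h_0+\tilde f,\mathbb I_\mu)$ has a return map within $\varepsilon_1$ of $F$ in $C^k$;*
- *along all trajectories defining this return map, $\gamma$ stays in the layer.*

We first use the jet of $P$ to carry a small box around a circle in $\Sigma$, stretching it strongly on the way. When the box is very long in one direction and very thin in another, a tiny bump on the body acts on it as a shear of order one.

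*Proof.* By Lemma 11 we may assume that $F=S_{\bar\nu}\circ\dots\circ S_1$, where each $S_\nu$ is a shear or an overshear. We use a parameter $\varepsilon=2\pi/N$, with $N\to\infty$. Implied constants do not depend on $\varepsilon$.

**Step 1: coordinates and exponents.**

Fix $\phi_*\in J_0$. Choose an invertible matrix $M$ such that:

- $\ell_{\phi_*}(My)$ is a nonzero multiple of $y_1+y_3$;
- $v=M^{-1}b_{\phi_*}$ has $v_2v_3\ne0$;
- $\ell_\phi(e_3+My)>0$ for all $\phi$ and all $|y|\le2$.

The first two conditions can be met because $GL_3$ acts transitively on pairs of a nonzero vector and a nonzero covector with given pairing. The third follows on scaling $M$ down.

Use cylindrical coordinates
$$y=((1+w_1)\cos\vartheta,\ (1+w_1)\sin\vartheta,\ w_2).$$
At all but finitely many points of the circle $w=0$, both $v$ and $d(y_1+y_3)$ have three nonzero components in the coordinates $(w_1,w_2,\vartheta)$. Choose such points $0<\vartheta_1<\dots<\vartheta_{\bar\nu}<\pi$.

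Put $\Gamma=4k+19$ and $a_3=6\Gamma$. Choose trigonometric polynomials $a_1\ge1/4$ and $a_2>1/4$ with the following properties.

- The function $a_1$ equals $1/4$ exactly at the points $\vartheta_\nu$ belonging to overshears, and $a_1''>0$ there.
- Suppose that $S_\nu$ is the shear $U_i\mapsto U_i+p(U_j)$, and let $l$ be the remaining index. Then at $\vartheta_\nu$,
$$3<a_j<a_l<a_i,\qquad a_i>\Gamma(a_j+1),\tag{9}$$
and at $2\pi-\vartheta_\nu$ we have $a_1,a_2>3$.

The inequalities (9) are compatible with $a_3=6\Gamma$: when $j\ne3$, take $a_j$ near $4$. For $a_1$ one can take $1/4$ plus a suitable positive trigonometric polynomial times $\prod(1-\cos(\vartheta-\vartheta_\nu))$, the product being over the overshears.

**Step 2: a model flow.**

Let $c(\vartheta)$ be a trigonometric polynomial, and let $V$ be the vector field
$$\dot\vartheta=1,\qquad\dot w_1=(\log\varepsilon)\,a_1'(\vartheta)w_1,\qquad\dot w_2=(\log\varepsilon)\,a_2'(\vartheta)w_2+|\log\varepsilon|^{1/2}\varepsilon^{-1/4}c(\vartheta)w_1w_2.$$
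Introduce the moving charts
$$\psi_t(U):\quad(w_1,w_2,\vartheta)=\big(\varepsilon^{a_1(t)}U_1,\ \varepsilon^{a_2(t)}U_2,\ t+\varepsilon^{a_3}U_3\big).$$
In these charts the equations become
$$\dot U=(0,\ k_\varepsilon(t)U_1U_2,\ 0)+o(1),\qquad k_\varepsilon(t)=|\log\varepsilon|^{1/2}c(t)\,\varepsilon^{a_1(t)-1/4}.\tag{10}$$
The error is uniform in $t$, with all $U$-derivatives on compact sets.

By Laplace's method, $k_\varepsilon$ is bounded in $L^1$. It concentrates at the overshear points, with masses $c(\vartheta_\nu)\sqrt{2\pi/a_1''(\vartheta_\nu)}$. Choose $c$ so that these masses are the parameters of the overshears $S_\nu$.

Consider the flow of (10) without its error term, with each shear $S_\nu$ inserted at a time tending to $\vartheta_\nu$. The resulting map over one period converges to $F$. Fix $R$, independent of $\varepsilon$, such that all intermediate images of $\mathbb B$ lie in $(R-1)\mathbb B$. We call $\psi_t(R\mathbb B)$ a *box*. Every box lies in the region $|w|=O(\varepsilon^{1/4})$.

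**Step 3: realizing the model by a shape.**

Let $m_0=2+\max_{i,t}a_i(t)$. The Cartesian components of $\varepsilon V$ are polynomials in $y$ and $(y_1^2+y_2^2)^{-1/2}$, with coefficients $O(\varepsilon^{2/3})$.

Truncate the Lie series of $\exp(\varepsilon V)$ at a sufficiently high fixed order. Then replace $(y_1^2+y_2^2)^{-1/2}$ by a Taylor polynomial in $y_1^2+y_2^2-1$ of sufficiently high fixed order. We obtain polynomial maps $\Phi_\varepsilon$, of degree at most some $D$ independent of $\varepsilon$, such that:

- the coefficients of $\Phi_\varepsilon-\mathrm{id}$ are $O(\varepsilon^{2/3})$;
- $\Phi_\varepsilon-\exp(\varepsilon V)=O(\varepsilon^{m_0})$ in $C^k$ on all boxes.

Identify $y$ with a point of $\Sigma$ by
$$u=\delta(e_3+My),\qquad\delta=\varepsilon^{1/(3(D+k+1))}.$$
In the coordinate $u$, the coefficients of $\Phi_\varepsilon-\mathrm{id}$ are $O(\varepsilon^{1/3})$. Fix $n_0\ge D+k$ such that $\delta^{n_0}\le\varepsilon^{m_0}$.

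By Proposition 10(2), there is $f_\varepsilon=O(\varepsilon^{1/3})$, in a fixed finite-dimensional space, for which the Poincaré map $P_\varepsilon$ of $h_0+f_\varepsilon$ has $n_0$-jet $\Phi_\varepsilon$. These maps are bounded in $C^{n_0+1}$. Taylor's theorem gives $P_\varepsilon-\Phi_\varepsilon=O(\delta^{n_0})$ in $C^k$, in the coordinate $y$ on $|y|\le2$. Hence, in $C^k(R\mathbb B)$ and uniformly in $t$,
$$\psi_{t+\varepsilon}^{-1}P_\varepsilon\psi_t=O_{\tau(t)}+o(\varepsilon),\qquad\tau(t)=\int_t^{t+\varepsilon}k_\varepsilon.\tag{11}$$

From now on, $x_\phi$ and $B_\phi$ refer to the body $h_0+f_\varepsilon$, while the coordinate $x$ remains that of $h_0$. Since $\varepsilon^{1/3}/\delta\to0$,
$$\delta^{-1}x_\phi\big(\delta(e_3+My)\big)\longrightarrow\ell_\phi(e_3+My)\tag{12}$$
with all derivatives.

**Step 4: separating the contact curves.**

Let $H(t)$ be the left side of (12) at $\phi=\phi_*$ and $y=\psi_t(0)$. It converges smoothly to a constant plus a nonzero multiple of $\cos t$.

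Put $t_n=t_0+n\varepsilon$ and $n_\nu=\lfloor\vartheta_\nu/\varepsilon\rfloor$. We claim that $t_0\in[0,\varepsilon]$ can be chosen so that, for every shear $S_\nu$,
$$|H(t_n)-H(t_{n_\nu})|\ge\varepsilon^2\qquad(0\le n<N,\ n\neq n_\nu).\tag{13}$$
For $t_n$ away from $\vartheta_\nu$ and $2\pi-\vartheta_\nu$, the difference is bounded away from zero. Near $\vartheta_\nu$, the inequality follows because $H'$ is bounded away from zero.

Near $2\pi-\vartheta_\nu$, only boundedly many $n$ can violate (13). For each of them, the derivative of the difference with respect to $t_0$ is bounded away from zero, since the two slopes have opposite signs. So the excluded values of $t_0$ have measure $O(\varepsilon^2)$. This proves the claim.

The boxes near $\vartheta_\nu$ and $2\pi-\vartheta_\nu$ have diameter $O(\varepsilon^3)$ in $y$, and all boxes have diameter $o(1)$. Put $x_\nu=\delta H(t_{n_\nu})$. It follows that every trajectory from a box with index $n\ne n_\nu$ crosses longitude $\phi_*$ with
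$$|x-x_\nu|\ge\delta\varepsilon^2/2.\tag{14}$$

**Step 5: inserting the shears.**

Let $S_\nu$ be the shear $U_i\mapsto U_i+p(U_j)$. Put
$$t=t_{n_\nu},\qquad\lambda=\delta\varepsilon^{a_j(t)},\qquad\eta=\delta\varepsilon^{a_i(t)}.$$
By (9), $\eta\le\lambda^\Gamma$. Choose compactly supported smooth functions $\beta$ and $\Psi$, with $\int\beta=1$, and set
$$f_\nu(\phi,x)=\frac\eta\lambda\,\beta\Big(\frac{\phi-\phi_*}{\lambda^2}\Big)\,\Psi\Big(\frac{x-x_\nu}\lambda\Big).$$
Then $\|f_\nu\|_{C^{k+4}}=O(\eta\lambda^{-2k-9})$, which tends to zero. The remainder in Lemma 8 is $O(\eta^2\lambda^{-4k-18})=o(\eta)$.

The $j$-th direction of the box is strictly the longest. By (12) and the choice of $\vartheta_\nu$,
$$\big(x_\phi(\psi_tU)-x_\nu\big)/\lambda\longrightarrow\alpha U_j,\qquad\alpha\ne0,$$
in $C^k(R\mathbb B)$, uniformly for $|\phi-\phi_*|=O(\lambda^2)$. By Lemma 8, adding $f_\nu$ therefore precomposes $P_\varepsilon$ with a map whose displacement on this box is
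$$\eta\big(\Psi'(\alpha U_j)\,b_{\phi_*}+o(1)\big).$$
Here the displacement is measured in $u$, and the error is $C^k$-small as a function of $U$.

The $i$-th direction of the box is strictly the thinnest. So, in the coordinates $U$, the other two components of the displacement tend to zero. The $i$-th component tends to $\alpha'\Psi'(\alpha U_j)$, where $\alpha'\ne0$ is the corresponding cylindrical component of $v$. Choose $\Psi$ so that this equals $p(U_j)$ for $|U_j|\le R$. The inserted map then converges to $S_\nu$ in $C^k(R\mathbb B)$.

Since $\lambda\le\delta\varepsilon^3$, (14) shows that trajectories from all other boxes miss the support of $f_\nu$. The bump moves a trajectory by $O(\|f_\nu\|_{C^2})=o(\delta\varepsilon^2)$. Hence all the bumps can be added simultaneously without interfering.

**Step 6: conclusion.**

Compose the $N$ steps. The errors in (11) sum to $o(1)$, and $\sum_n|\tau(t_n)|$ is bounded. The number of inserted maps is fixed. The discrete Gronwall inequality, applied to derivatives up to order $k$, shows that the orbits remain in the boxes and that the composition converges to $F$ in $C^k(\mathbb B)$.

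We have $\psi_{t_N}=\psi_{t_0}$. The intermediate boxes are disjoint from the initial one, because their $\vartheta$-ranges are disjoint. So the composition is a first return map.

By (12), along all these trajectories $x/\delta$ stays in a fixed compact subinterval of $(0,\infty)$. Multiply $f_\varepsilon$ by $\chi(x/\delta)$, where $\chi\in C_c^\infty(0,\infty)$ equals one near this interval. The trajectories do not change. The new function has $C^k$ norm $O(\varepsilon^{1/3}\delta^{-k})$, which tends to zero. For small $\varepsilon$, the function
$$\tilde f=\chi(x/\delta)f_\varepsilon+\sum_\nu f_\nu$$
has all the required properties. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Start with a body from Proposition 10. Let $(F_j)$ be a sequence in $\mathrm{Emb}$ all of whose tails are dense. Apply Proposition 12 to $F_j$, with $k=K+j$ and rapidly decreasing tolerances. Choose each layer closer to $x=0$ than the previous ones, so that the layers are disjoint.

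The sum $h=h_0+\sum\tilde f_j$ is smooth and arbitrarily $C^K$-close to $1$. On the $j$-th layer it equals $h_0+\tilde f_j$. Hence all the constructed return maps survive, and they are dense in $\mathrm{Emb}$.

It remains to make the density constant. For a homogeneous body of mass one, consider the moments $(\int y\,dm,\int y\otimes y\,dm)\in\mathbb R^9$. They depend smoothly on $h\in C^2$. Their derivative at $h=1$ is
$$f\longmapsto\frac3{4\pi}\int_{S^2}f(\gamma)\,\Big(\gamma,\ \gamma\otimes\gamma-\tfrac15\mathrm{Id}\Big)\,d\gamma.$$
The nine component functions are analytic and linearly independent. So this derivative is an isomorphism on some nine-dimensional space of smooth functions supported in the southern hemisphere.

By the implicit function theorem, a small correction in this space puts the centre of mass of the homogeneous body at the origin, and makes its inertia tensor exactly $\mathbb I_\mu$. All our trajectories have $\gamma$ in the northern hemisphere, so they are unaffected. Since $h$ is $C^2$-close to $1$, the body is strictly convex. ∎

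*Proof of Corollary 2.* Every $F\in\mathrm{Emb}$ is a limit of return maps belonging to distinct layers. Locally maximal hyperbolic sets and hyperbolic attractors persist up to conjugacy. This gives the first assertion of part 1.

For the second assertion, take the product of an orientation-preserving map of the disc having a Plykin attractor [15] with a contraction of the line, rescaled to fit in $\mathbb B$. Nearby return maps give hyperbolic attractors of the flow, and their SRB measures are provided by [9].

Finitely many return maps persist, and vary continuously, under small changes of the shape, inertia tensor and energy. Polynomials are dense in $C^\infty(S^2)$, and the moments depend continuously on $h$. This proves part 2.

For part 3, take $F$ linear with no eigenvalue equal to $1$. Every nearby return map has a fixed point whose derivative is close to $F$. By [1], nonholonomic Jacobi fields correspond to solutions of the linearized flow, so this derivative is their reduced monodromy. ∎

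**Remark.** For the ball, the contact force is $-g\gamma$. It depends continuously on $\mathbb I$ and on $h\in C^2$. So for $g>0$ and any prescribed positive coefficient of static friction, the body in Theorem 1 can be chosen so that its contact force stays inside the friction cone on the whole energy level.
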